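# Attenuation of singularities of positive closed currents on projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed positive $(1,1)$-current on a projective manifold becomes, on a smooth projective birational model, the sum of a simple normal crossing divisor and of a current with arbitrarily small Lelong numbers. This was known for surfaces, by work of Favre–Jonsson and Guedj. It answers a question of Dinew, Guedj and Zeriahi for projective manifolds of every dimension. The proof is an induction on the dimension, in which fibrewise Bergman norms transfer the singularities to the base of a fibration by lines.

**Résumé.** Nous montrons que tout courant positif fermé de type $(1,1)$ sur une variété projective lisse devient, sur un modèle birationnel projectif lisse, la somme d'un diviseur à croisements normaux simples et d'un courant dont les nombres de Lelong sont arbitrairement petits.

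**Contents**

§0. Introduction
§1. Totally bounded families of singularities
§2. Resolutions with small discrepancies
§3. Fibrewise Bergman norms and their trees
§4. $L^2$ extension and Puiseux expansions
§5. The Farey model and the induction step
§6. Attenuation on projective manifolds

**Key words:** closed positive current, Lelong number, desingularization, $L^2$ extension theorem, valuation, quotient singularity

**A.M.S. Classification:** 32U25, 32U40, 32S45, 14E15

## §0. Introduction

The aim of this paper is to prove an approximate form of Hironaka's theorem for closed positive $(1,1)$-currents. An exact form does not exist. For instance, no modification turns the singularity of $\max(\log|z_1|,\sqrt2\log|z_2|)$ into a divisor. One can only ask that the part which is not a divisor be small.

**0.1. Definition.** *Let $\pi:X'\to X$ be a birational morphism of projective manifolds, and $D=\sum D_i$ a simple normal crossing divisor on $X'$. For a closed positive $(1,1)$-current $T$ on $X$, write*
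$$\pi^*T=\sum a_i[D_i]+S,$$
*where $a_i$ is the generic Lelong number along $D_i$. The "residual Lelong number" of $T$ at $p\in X'$ is $\nu_D(T,p)=\nu(S,p)$. We call $(X',D)$ an "$\varepsilon$-attenuation" of $T$ if $\nu_D(T,p)\le\varepsilon$ for all $p\in X'$.*

We use the same terms for quasi-plurisubharmonic (quasi-psh) functions.

**0.2. Main Theorem.** *Let $X$ be a complex projective manifold of any dimension and $T$ a closed positive $(1,1)$-current on $X$. Then $T$ has an $\varepsilon$-attenuation for every $\varepsilon>0$.*

Attenuation of psh singularities was considered by Kiselman [Kis94], and the effect of blowing up points was studied by Blel and Mimouni [BM05]. In dimension 2, the theorem is due to Favre and Jonsson [FJ05, Th. 7.1] for germs and to Guedj [Gue05] for compact complex surfaces. Dinew, Guedj and Zeriahi [DGZ16, §5] ask whether it holds in dimension $n\ge3$. Theorem 0.2 settles the projective case. We do not treat non-algebraic manifolds. Also, our $\pi$ is the blow-up of an ideal, and is not claimed to factor into blow-ups with smooth centers.

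Demailly's approximation theorem gives analytic singularities which differ from those of $T$ by at most $1/M$ times the log discrepancy. This does not suffice, since resolving them may create discrepancies much larger than $M$. Moreover, when $n\ge3$, further blow-ups can increase residual Lelong numbers.

We proceed as follows. As in the work of de Jong [dJ96], Bogomolov–Pantev [BP96] and Abramovich–de Jong [AdJ97], we fibre the variety by curves. On each fibre, $T$ defines an $L^2$ norm on the polynomials of a fixed degree $d$. The roots of a general polynomial of norm 1 follow all clusters of $T$ whose mass is large compared with $1/d$. By Berndtsson's theorem [Ber09], the invariants of this norm are quasi-psh functions on the base, and we attenuate them by induction. Only then do we choose the roots, by means of the Ohsawa–Takegoshi theorem. They yield an orbifold model whose residual Lelong numbers are $O(1/d)$ and whose local groups have order polynomial in $d$. This orbifold can be resolved at the cost of a factor $O(d^{1/2})$.

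## §1. Totally bounded families of singularities

The induction requires a statement about families. We normalize $dd^c$ by $dd^c\log|z|=\delta_0$. If $v=a\,\mathrm{ord}_F$ is a divisorial valuation, $v(\varphi)$ denotes $a$ times the generic Lelong number of $\varphi$ along $F$, and $A_X(v)$ denotes the log discrepancy (see [BFJ08]). We put
$$\mathrm{dist}(\varphi,\psi)=\sup_v\frac{|v(\varphi)-v(\psi)|}{A_X(v)}.$$
A family is *totally bounded* if it has a finite $\varepsilon'$-net for this pseudo-distance, for every $\varepsilon'>0$.

**1.1. Elementary properties.**

1. *We have $v(\varphi)\le A_X(v)\sup_x\nu(\varphi,x)$.*
2. *The number $\nu_D(\varphi,p)=\mathrm{ord}_p(\varphi)-\sum_{D_i\ni p}\mathrm{ord}_{D_i}(\varphi)$ is continuous in $\varphi$ for $\mathrm{dist}$.*
3. *Let $D=\{y_1\cdots y_l=0\}$ in coordinates centered at $p$, and let $v$ be monomial in these coordinates, with integer weights in $[1,C]$. Then*
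$$0\le v(\varphi)-\sum_{j\le l} v(y_j)\,\mathrm{ord}_{y_j}(\varphi)\le C\,\nu_D(\varphi,p).$$
4. *Given a totally bounded family and $a>0$, only finitely many prime divisors of $X$ have coefficient $\ge a$ in some member.*

Property (1) follows from Skoda's theorem [Sko72] that $e^{-2\varphi}$ is integrable near $x$ when $\nu(\varphi,x)<1$. The others are immediate.

Now let $X=(\mathbb P^1)^n$, and let $\omega\in c_1(\mathcal O(1,\dots,1))$ be the sum of the Fubini–Study forms. "Degree $\le c$" means degree $\le c$ in each variable.

**1.2. Lemma.** *Let $c$ be a positive integer. Every $c\,\omega$-psh function $\varphi$ is a limit, for $\mathrm{dist}$, of effective $\mathbb Q$-divisors of degree $\le c+n$.*

*Proof.* The multiplier ideals satisfy
$$Mv(\varphi)-A_X(v)\le v(\mathcal I(M\varphi))\le Mv(\varphi).$$
The left inequality expresses integrability along $F$. The right one comes from the Bergman kernel approximation ([Dem92], [DK01, Th. 4.2]). By Nadel vanishing [Nad90] and Castelnuovo–Mumford regularity, $\mathcal I(M\varphi)$ is generated by sections of degree $Mc+n$. Take $M'$ general such sections. On a log resolution their moving parts form a reduced normal crossing divisor, on which any $v$ takes a value $\le A_X(v)$. Hence the sum of their divisors, divided by $MM'$, is at distance $\le2/M$ from $\varphi$. ∎

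**1.3. Theorem.** *Let $\mathcal F$ be a totally bounded family of $c\,\omega$-psh functions on $(\mathbb P^1)^n$. For every $\varepsilon>0$, the members of $\mathcal F$ have a common $\varepsilon$-attenuation.*

For $n=1$ this is 1.1 (4). The induction step occupies §§3–5. For each $M$, approximate a finite $1/M$-net of $\mathcal F$ within $1/M$ by Lemma 1.2. The resulting divisors form a totally bounded family whose closure contains $\mathcal F$. By 1.1 (2) we may therefore assume, after increasing $c$, that *$\mathcal F$ consists of effective $\mathbb Q$-divisors of degree $\le c$, with $c$ a positive integer.*

## §2. Resolutions with small discrepancies

We use the language of [KKMS73]. A *marked cone* is a rational simplicial cone with a lattice vector chosen on each edge. Its *index* is the index of the subgroup spanned by these vectors in the lattice of the cone. The *height* is the linear form equal to 1 on the marked vectors.

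Unimodular triangulations by vectors of small height were studied in [TB16] and [Tha19], where a bound polynomial in the index is reached. We need an arbitrarily small exponent.

**2.1. Lemma.** *Given $n$ and $\lambda>0$, there is $\mu_0$ with the following property. Every marked cone of dimension $\le n$ and index $\ge\mu_0$ has a face $F$ and a regular triangulation of $F$ such that, for some $h_0\ge2$:*

1. *the new marked vectors lie in the relative interior of $F$ and have height $\le h_0$;*
2. *each maximal cone has index at most $h_0^{-1/\lambda}$ times that of $F$.*

When $F$ is an edge, this means that its marked vector is shortened.

*Proof.* Otherwise the statement fails for the orthant of some $\mathbb R^k$ and a sequence of lattices $L_i\supset\mathbb Z^k$ whose indices tend to infinity. We may assume that $L_i/\mathbb Z^k$ converges, in the Hausdorff sense, to a closed subgroup $G$ of the torus.

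If a coordinate has finite image on $G$, it maps $L_i/\mathbb Z^k$ into this finite image for large $i$, because the circle has no small subgroups. So $G$ is infinite, and its Lie algebra is a nonzero rational subspace. Choose in it an integer vector $p$ of maximal support, and let $F$ be the face with this support. The same remark shows that every point of $\mathbb Rp+\mathbb Z^k$ in the span of $F$ is a limit of points of $L_i$ lying in that span.

Write $p=p^+-p^-$, where we may suppose $p^+\ne0$, and fix a large integer $K$. If $p^-=0$, make the star subdivision of $F$ at $w_1=p/K$. Otherwise make successive star subdivisions at
$$w_a=p^-+\frac aK\,p,\qquad a=1,\dots,K-1.$$
Since $w_{a+1}$ is a positive combination of $w_a$ and $p^+$, the maximal cones arise from $F$ in one of three ways:

- an edge $i$ with $p_i>0$ is replaced by $w_1$;
- an edge $j$ with $p_j<0$ is replaced by $w_{K-1}$;
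- two such edges are replaced by $w_a,w_{a+1}$.

The relative determinants are $|p_i|/K$, $|p_j|/K$ and $|p_ip_j|/K$. The heights are at most $\|p\|_1$, whatever $K$ is.

Put $h_0=2\|p\|_1$, and choose $K$ so that the determinants are $<h_0^{-1/\lambda}$. The triangulation is regular, and remains a regular triangulation when its interior vectors are slightly moved. Moving them into $L_i$ gives a contradiction. ∎

**2.2. Proposition.** *Let $\Sigma$ be a finite complex of marked cones of dimension $\le n$ and index $\le\mu$. For every $\lambda>0$, it has a regular unimodular subdivision whose primitive generators have height $\le C(n,\lambda)\mu^\lambda$. Cones of index 1 are not subdivided.*

*Proof.* As long as some cone has index $\ge\mu_0$, apply Lemma 2.1 to it, and extend the triangulation of $F$ by joins to the cones containing $F$. Maximal cones are replaced by cones of smaller index, so the process stops. The quantity
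$$(\text{largest original height of a generator})\times(\text{index})^\lambda$$
does not increase from a maximal cone to its pieces. At the end, therefore, all heights are $\le\mu^\lambda$ and all indices are $<\mu_0$.

Finish with star subdivisions at nonzero lattice points of fundamental parallelepipeds. Each of them lowers the index and multiplies heights by at most $n$, so we lose at most a factor $n^{\mu_0}$. A composition of regular subdivisions is regular. ∎

**2.3. Definition.** *Let $Y$ be a normal projective variety and $D=\sum_{i\in I}D_i$ a reduced divisor, where the $D_i$ may be reducible. A "$\mu$-chart" at $p\in Y$ is a presentation $(Y,p)=(\mathbb C^n,0)/G$, with $G$ a diagonal group of order $\le\mu$, such that:*

1. *the $D_j$ through $p$ lift to distinct coordinate hyperplanes $\{z_j=0\}$, $j\in J\subset I$;*
2. *$G$ acts faithfully on $(z_j)_{j\in J}$, and trivially on all other coordinates except possibly one, denoted by $u$.*

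**2.4. Proposition.** *Assume that $(Y,D)$ has a $\mu$-chart at every point, and let $\lambda>0$. There is a projective resolution $X'\to Y$, with a simple normal crossing divisor $D'$ containing the preimage of $D$, which has the following property. If a quasi-psh function $\varphi$ has residual Lelong number $\le\varepsilon'$ at the origin of some chart at $p$, then*
$$\nu_{D'}(\varphi,p')\le C(n,\lambda)\,\mu^\lambda\varepsilon'\quad\text{for all $p'$ above $p$.}$$

*Proof.* A chart describes $Y$, up to a smooth factor, by the orthant of $\mathbb R^J\oplus\mathbb Re_u$ and a lattice $L$ in which $e_u$ is primitive. We mark the primitive vectors. This does not increase indices and can only increase heights.

The pairs consisting of a set $J\subset I$ with $|J|\le n$ and a lattice containing $\mathbb Z^J$ with index $\le\mu$ form a finite cone complex. Applying Proposition 2.2 to it, we obtain subdivisions for all these pairs, compatible with faces. They come with a strictly concave piecewise linear function $\phi$. We may take $\phi$ zero on the marked vectors which are primitive, and positive on all other rays.

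*Step 1.* Subdivide the face $\mathbb R_+^J$, with its lattice $L\cap\mathbb R^J$, and join with $e_u$. These local modifications are defined by valuations monomial in the equations of $D$. So they glue to a projective modification, which again has $\mu$-charts. We may now assume that $L\cap\mathbb R^J=\mathbb Z^J$ everywhere.

*Step 2.* We make the action on $u$ trivial; this is a quantitative form of the torification of [AdJ97]. Let $\bar L$ be the projection of $L$ to $\mathbb R^J$, and take the chosen subdivision for $(J,\bar L)$. Lift each primitive generator $\bar w$, other than a standard basis vector, to the unique $w\in L$ with $0<w_u\le1$. Consider the ideals
$$\mathfrak b_k=\{f\,;\ w(f)\ge k\phi(\bar w)\ \text{for all these } w\}.$$

These ideals do not depend on the choice of $u$. Indeed, let $J'$ be the support of $\bar w$. Since $\bar L\cap\mathbb R^{J'}\ne\mathbb Z^{J'}$, the stabilizer of the generic point of $\{z_{J'}=u=0\}$ acts nontrivially on $u$. Every monomial with the same character as $u$ therefore has positive $w$-value. This value is congruent to $w_u$ modulo 1, hence is $\ge w_u$. Thus the valuation $w$ is unchanged by an equivariant change of the coordinate $u$. By compatibility with faces, the $\mathfrak b_k$ glue, and we take $\mathrm{Proj}\bigoplus\mathfrak b_k$.

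Its local fan is the normal fan of the polyhedron $\{m\ge0\,;\ m\cdot w\ge\phi(\bar w)\}$. A small perturbation of the positive values of $\phi$ makes this fan simplicial. The facet $m_u=0$ has the chosen subdivision of $(J,\bar L)$ as its normal fan. So the cones containing $e_u$ are generated by $e_u$ and by lifts of parts of bases of $\bar L$, and are unimodular. All other rays correspond to components of $D$ or to exceptional divisors, which we add to $D$. The heights are $O(\mu^\lambda)$ and the indices are $O(\mu^{1+n\lambda})$.

*Step 3.* Repeat Step 1. All cones become unimodular. After renaming $\lambda$, we have a resolution which is toric over every chart, with heights $\le C\mu^\lambda$.

Let $S$ be the residual part of $\varphi$ in the chart. For $\varepsilon''>\varepsilon'$, the function $e^{-2S/\varepsilon''}$ is integrable there. Near $p'$, the volume form of the chart has density comparable to $\prod|\zeta_i|^{2(h_i-1)}$, where the $\zeta_i$ are equations of the toric divisors through $p'$ and the $h_i$ are their heights. Integrability along the exceptional divisor of the blow-up of $p'$ gives
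$$\nu(S,p')\le\varepsilon''\Big(n+\sum(h_i-1)\Big).$$
Since $\nu_{D'}(\varphi,p')\le\nu(S,p')$, the proposition follows. ∎

## §3. Fibrewise Bergman norms and their trees

**3.1. Technical setting.** Let $n\ge2$, and write $X=B\times\mathbb P^1$ with $B=(\mathbb P^1)^{n-1}$ and fibre coordinate $x$. Fix an integer $t\ge n$, to be chosen in 5.5 in terms of $n,c,\varepsilon$ only. Put $d=4ct$, and let $V$ be the space of binary forms of degree $d$.

By 1.1 (4), finitely many prime divisors dominating $B$ have coefficient $>1/4t$ in some member of $\mathcal F$. Let $h$ be their reduced equation. Each of its irreducible factors has degree $\le d$ in $x$. We delete these components from all members, and the family remains totally bounded. It suffices to attenuate the new family by a pair $(X',D')$ such that $D'$ contains the preimage of $\{h=0\}$.

Let $v$ be a divisorial valuation of $\mathbb C(B)$. Extend it to a complete algebraically closed field $K$ with value group $\mathbb R$. We use the tree of closed chordal balls of $\mathbb P^1(K)$ (see [BR10]). The ball $E(a,s)$ has center $a$ and *depth* $s\ge0$, the valuation of its radius. The root $O=\mathbb P^1(K)$ has depth 0. Let $s(E)$ be the depth of $E$, and let $(E\cdot a)$ be the depth of the smallest ball containing $E$ and $a$.

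The generic valuation of a binary form $F$ on $E$ is
$$F(E)=F(O)+\sum_{F(a)=0}(E\cdot a),$$
where $F(O)$ is the least valuation of a coefficient. We also write $F(v;a,s)$ for $F(E(a,s))$.

If $T=\frac1M\mathrm{div}\,P$, put $T(E)=P(E)/M$. The *mass* of $T$ in a set is $1/M$ times the number of roots of $P$ in it. Along a path leaving $O$, the slope of $T$ is the mass of the current ball, and is at most $c$.

A ball with algebraic center and rational depth defines a divisorial valuation on $X$, of log discrepancy $A_B(v)+s(E)$. This is clear for a rational center, and follows in general from the Hurwitz formula after a finite base change.

A *lattice* in $V\otimes K$ is the span of a basis over the valuation ring. Two lattices are *$\varepsilon'$-close* if each, multiplied by a scalar of valuation $\varepsilon'$, lies in the other. For a lattice $\mathfrak B$, put $H(E)=\min_{R\in\mathfrak B}R(E)$. Along paths leaving $O$, this function is concave and nondecreasing, with integer slopes. The *tree* of $\mathfrak B$ is
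$$\Gamma(\mathfrak B)=\{E\,;\ H\text{ is strictly increasing on }[O,E]\}.$$
A *general* element of $\mathfrak B$ is a combination of a given basis with general complex coefficients.

**3.2. Lemma.**

1. *For general $R,R'\in\mathfrak B$, the tree $\Gamma(\mathfrak B)$ consists of the balls containing a root of $R$ and a root of $R'$. In particular it has at most $d$ balls of each depth.*
2. *If $\mathfrak B,\mathfrak B'$ are $\varepsilon'$-close, each ball of $\Gamma(\mathfrak B)$ has an ancestor in $\Gamma(\mathfrak B')$ at distance $\le3\varepsilon'$.*

*Proof.* (1) A general element coincides with $H$ on any given finite subtree. Indeed, by concavity it suffices to check this at one interior point of each segment on which $H$ is linear. Now $\Gamma(\mathfrak B)$ lies in the tree spanned by the roots of a basis. So $R$ and $R'$ have roots in each of its balls. We may also require $R'=H$ on the tree spanned by the roots of $R$, and this gives the converse.

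(2) Let $E'$ be the ancestor of $E\in\Gamma(\mathfrak B)$ at distance $3\varepsilon'$ (if there is none, take $O$). Then $H(E)-H(E')\ge3\varepsilon'$, whence $H'(E)>H'(E')$. By concavity, $E'\in\Gamma(\mathfrak B')$. ∎

For $T\in\mathcal F$ we define
$$N_T(R)=\inf_E\big(R(E)-tT(E)+s(E)\big),\qquad \mathfrak B_T(v)=\{R\,;\ N_T(R)\ge0\},$$
and we put $\Gamma_T(v)=\Gamma(\mathfrak B_T(v))$. Each root of $P$ has mass $\le1/4t$, so the infimum is attained at one of the finitely many vertices of the tree spanned by $O$ and these roots. Hence $\mathfrak B_T(v)$ is a lattice, and it is compatible with extensions of $K$. Its elements satisfy $R(O)\ge0$.

**3.3. Lemma.** *Every ball in which $T$ has mass $\ge2/t$ belongs to $\Gamma_T(v)$.*

*Proof.* Put $g=tT-s$, and let $m$ be $t$ times the mass. If the claim fails for $E$, then $H(E')=H(E)$ for some strict ancestor $E'$. Let $U$ be the maximal open disc of $E'$ containing $E$, so that $m(U)\ge2$. An element of $\mathfrak B_T(v)$ attaining $H(E)$ has no root in $U$, and is therefore constant on $U$. Hence $H(E')\ge\sup_Ug$.

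The integral part is superadditive. So in each maximal open disc $U'$ disjoint from $U$ we can place $\lfloor m(U')\rfloor$ points, with at least $\lfloor m(U'')\rfloor$ of them in each subdisc $U''$. Add one point $a\in U$. Complete to $d$ points in a residue class not meeting $U$, and let $R_1$ have these roots.

The slope of $R_1-g$ is at most $2-m(U)\le0$ on $[O,E']$. It is nonnegative on the branches leaving this segment outside $U$. We can thus scale $R_1$ so that $R_1\in\mathfrak B_T(v)$ and
$$R_1(E')=\max_{E''\subset U\ \text{or}\ E''=E'}\big(g(E'')-(E''\cdot a)+s(E')\big).$$
This maximum is $<\sup_Ug$, because $(E''\cdot a)>s(E')$ in $U$, and $g$ increases on entering $U$. Then $R_1(E')<H(E')$, a contradiction. ∎

Let $\Phi$ be a nonzero polynomial in variables $R_i\in V$, $\xi\in\mathbb C^2$ and a $2\times2$ matrix $W$. Assume that it is homogeneous in each $R_i$ and in $\xi$, and that its coefficients are sections of a line bundle of degree $\le k$ on $B$. Given members $T_i\in\mathcal F$, a quasi-psh function $\rho$ on $B$ and $\theta\in[0,1]$, put
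$$\Phi(v)=\min\big\{v(\Phi)\,;\ R_i\in\mathfrak B_{T_i}(v),\ v(\xi)\ge0,\ v(W)\ge\theta v(\rho)\big\}.$$

**3.4. Proposition.** *There is a quasi-psh function $\psi$ on $B$ with $v(\psi)=\Phi(v)$ for all divisorial $v$. It satisfies $dd^c\psi\ge-C(k+\deg\Phi)\,\omega$, where $C$ depends only on $c$, $t$ and a lower bound for $dd^c\rho$.*

*Proof.* Let $c_T$ be the degree of $T$ in $x$. In affine charts of $B$, consider the Bergman norm
$$\|R\|_y^2=\int_{\mathbb C}|R(x)|^2\,|P(y,x)|^{-2t/M}(1+|x|^2)^{tc_T-d-2}\,d\lambda(x).\tag{3.4.1}$$
Berndtsson's theorem [Ber09] states that the direct image of $K_{X/B}\otimes L$ is semipositive for the $L^2$ metric whenever $L$ is semipositive. Apply it to smooth decreasing approximations of the weight. It follows that the logarithm of the norm of a holomorphic section of a tensor product of the dual bundles is psh.

Let $\Phi_i$ be the component of degree $i$ in $W$. After inserting the Fubini–Study factors on $B$, the function
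$$\psi=\max_i\big(\log\|\Phi_i\|+i\theta\rho\big)$$
has the stated lower bound.

To compute $v(\psi)$, restrict to a general arc $\zeta\mapsto y(\zeta)$ transverse to the divisor of $v$. The roots of $P$ become Puiseux series in $\zeta$, with the same tree as over $K$. Cut the fibre into regions corresponding to the vertices of this tree and annuli corresponding to its edges.

After rescaling, the region of a vertex $E$ has a fixed shape, and the weight has integrable singularities on it. Its contribution to $\|R\|$ is therefore comparable, uniformly in $R$, to $|\zeta|^{s(E)-tT(E)}$ times the maximum of $|R|$ on the corresponding disc. By the three circles theorem, an annulus contributes at most a logarithmic factor times the contributions of its ends.

Now diagonalize over the valuation ring of convergent Puiseux series. We find that a basis of the lattice $\mathfrak B_T$ along the arc is orthonormal for (3.4.1), up to powers of $|\log|\zeta||$. The order of $\psi$ along almost every such arc is thus $\Phi(v)$. ∎

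The same computation applies locally to a linear form on $V$ with holomorphic coefficients. From now on we identify $\psi$ with the function $v\mapsto\Phi(v)$.

**3.5. The family on the base.** A *test form* is either $h$ or a variable $R\in\mathfrak B_T$, with $T\in\mathcal F$. Let $\mathcal R$ consist of $\mathrm{Disc}(h)$ and of the functions $\mathrm{Res}(R,R')$, where $R,R'$ are independent variables in the same $\mathfrak B_T$. Let $\mathcal G$ consist of the following functions.

- (a) $\det(R_0,\dots,R_d)$, with all $R_i\in\mathfrak B_T$. We denote this function by $\det_T$.
- (b) $\mathrm{Disc}(G)\,G(\xi)$, for a test form $G$.
- (c) The functions $v\mapsto\min(\rho(v),\rho'(v))$, for $\rho,\rho'\in\mathcal R$.
- (d) $\mathrm{Res}(F\circ(1+W),G)$, for $\theta\in[0,1]$ and $\rho\in\mathcal R$. Here $G$ is a test form. The form $F$ is a test form, equal to $G$ or independent of it, or else it is the equation $P$ of a member of $\mathcal F$. In the last case we divide the function by $M$.

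For fixed $F,G$ and generic $W$ of valuation $s$, the resultant in (d) has valuation
$$(\deg F)\,G(O)+\sum_{G(a)=0}F(v;a,s).\tag{3.5.1}$$

**3.6. Lemma.** *$\mathcal G$ is a totally bounded family of $c'\omega$-psh functions, for some $c'$.*

*Proof.* Proposition 3.4 gives $c'$. By 1.1 (1), all these functions are $O(A_B(v))$.

For a fixed $T_1\in\mathcal F$, the depths at which distinct roots separate are bounded by the valuation of a fixed discriminant. So $T_1(E)\le s(E)/4t+CA_B(v)$. Using a finite $1/4t$-net, we get
$$T(E)\le s(E)/2t+CA_B(v)$$
uniformly on $\mathcal F$. The infimum defining $N_T$ can thus be restricted to depths $O(A_B(v))$. It follows that $\mathfrak B_T(v)$ and $\mathfrak B_{T'}(v)$ are $C\,\mathrm{dist}(T,T')A_B(v)$-close.

Together with (3.5.1), this shows that the functions (a)–(d) depend in a Lipschitz way on the members involved, on their degrees $c_T$, on $\theta$ and on $\rho$. All these parameters range over totally bounded sets. ∎

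## §4. $L^2$ extension and Puiseux expansions

By induction, $\mathcal G$ has a common $\eta$-attenuation $(B',\Delta)$, where $\eta$ is as small as we like. We write $o(1)$ for any quantity bounded by a function of $\eta$ that tends to 0 with $\eta$ and depends only on $n,c,t,h$. Put
$$Q=d^n,\qquad e_j=\mathrm{ord}_{\Delta_j},\qquad r_j=\sup_{\rho\in\mathcal R}\rho(e_j)<+\infty.$$
By Lemma 3.2 (1), all balls of $\Gamma_T(e_j)$ have depth $\le r_j$.

Fix $b\in B'$ and coordinates $(y,y')$ at $b$ with $\Delta=\{y_1\cdots y_l=0\}$. Let $\mathcal V$ be the finite set consisting of $e_1,\dots,e_l$ and of the monomial valuations with integer weights in $[1,2Q^2]$. For $v\in\mathcal V$, put $v_j=v(y_j)$ and $r(v)=\sum v_jr_j$. A function $f$ is *almost additive* if
$$f(v)=\sum v_jf(e_j)+o(1)\qquad\text{for all }v\in\mathcal V.$$
By 1.1 (3), all members of $\mathcal G$ are almost additive.

Applying this to 3.5 (c), we see that any two vectors $(\rho(e_j))_{j\le l}$, $\rho\in\mathcal R$, are comparable up to $o(1)$. Choose $\rho\in\mathcal R$ which maximizes $\sum_j\rho(e_j)$ up to $\eta$. Then
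$$\rho(v)=r(v)+o(1)\qquad\text{on }\mathcal V.\tag{4.0.1}$$

The next lemma extends sections from a curve. The $L^2$ extension theorem is used in the same way in [DK01, Prop. 2.2] to control a singularity by its restriction.

**4.1. Lemma.** *For $T\in\mathcal F$, there are holomorphic germs $R_0,\dots,R_d$ at $b$ with values in $V$, and exponents $\lambda_k\in\mathbb Q^l$, such that the lattice spanned by the $y^{\lambda_k}R_k$ is $o(1)$-close to $\mathfrak B_T(v)$ for every $v\in\mathcal V$.*

*Proof.* If $l=0$, a constant basis works, since its span contains $\mathfrak B_T(v)$ and $\det_T(v)=o(1)$. Let $l\ge1$.

Take a general line through $b$ and a Puiseux basis of $\mathfrak B_T$ along it. The determinant of this basis has order $\det_T(\mathrm{ord}_b)$. Pass to the cover with coordinates $(y^{1/q'},y')$, where $q'\ge1/\eta$ is sufficiently divisible. The line lifts to a smooth curve $\gamma$, on which the basis is holomorphic. By the proof of 3.4, it is square integrable on $\gamma\times\mathbb C$ for the psh weight of (3.4.1).

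By the Ohsawa–Takegoshi theorem [OhT87], holomorphic functions on $\gamma\times\mathbb C$ that are $L^2$ for a psh weight have $L^2$ extensions to $\Omega\times\mathbb C$, where $\Omega$ is a small neighborhood of the origin in the cover. The $L^2$ condition forces our extensions to be polynomials of degree $\le d$ in $x$. On discs transverse to $\{y_j=0\}$, it gives $N_T\ge-1/q'$ at $e_j$.

The weight is invariant under the Galois group of the cover. So the eigencomponents of the extensions, which have the form $y^\lambda R$, satisfy the same inequality. By multilinearity we can choose $d+1$ of them whose determinant $J$ has order $\le\det_T(\mathrm{ord}_b)$ along $\gamma$. Thus
$$\mathrm{ord}_\gamma J\le\sum_j\det\nolimits_T(e_j)+\eta,\qquad e_j(J)\ge\det\nolimits_T(e_j)-o(1).$$
Now $J$ is a fractional monomial times a holomorphic function of $(y,y')$ not divisible by any $y_j$. The order of this function is an integer $\le o(1)$, so it is a unit. Hence $v(J)=\det_T(v)+o(1)$ on $\mathcal V$.

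At $e_j$, our lattice lies in $\mathfrak B_T(e_j)$ up to $o(1)$ and has almost the same determinant. The two lattices are therefore $o(1)$-close.

For the other $v$, consider the dual basis. Up to monomial factors it is holomorphic, so the logarithms of its dual norms are psh. Their values at the $e_j$ are $\ge-o(1)$. By the left inequality of 1.1 (3), so are their values at $v$. Thus $\mathfrak B_T(v)$ lies in our lattice up to $o(1)$, and we conclude again by comparing determinants. ∎

**4.2. Proposition.** *Fix finitely many members $T$ of $\mathcal F$. After a general constant change of the coordinate $x$, there are finitely many convergent series $a_\alpha\in\mathbb C\{y^{1/q'},y'\}$ and numbers $\theta_\alpha,\theta_{\alpha\beta}\in[0,1]$ as follows. The indices are divided into sets $A_T$ and a set $A_h$. The latter indexes the roots of $h$, and $\theta_\alpha=1$ on it. For all $v\in\mathcal V$ and all the given $T$:*

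1. *Each ball of either of the trees $\Gamma_T(v)$ and $\{E(a_\alpha,s)\,;\ \alpha\in A_T,\ s\le\theta_\alpha r(v)\}$ has an ancestor in the other at distance $o(1)$.*
2. *For all $\alpha,\beta$, we have $\min(v(a_\alpha-a_\beta),r(v))=\theta_{\alpha\beta}r(v)+o(1)$.*
3. *For all $\alpha$ and $\theta\in[0,1]$, the function $v\mapsto T(v;a_\alpha,\theta r(v))$ is almost additive.*
4. *For each $j$, the exponents $\chi\in\mathbb Q^l$ of $a_\alpha$ with $\chi_j<\theta_\alpha r_j-o(1)$ lie in a lattice containing $\mathbb Z^l$ with index $\le d$. For $\alpha\in A_h$, all exponents do.*

*Proof.* We first construct the series. Substitute $R=\sum c_ky^{\lambda_k}R_k$ into $\mathrm{Disc}(R)R(\xi)$. The coefficient of a monomial $c^I\xi^{I'}$ is $y^{\sum I_k\lambda_k}$ times a holomorphic function. Consider a coefficient of least order at $b$. By almost additivity of 3.5 (b), its holomorphic factor is a monomial times a unit, and its $e_j$-value is minimal up to $o(1)$ for every $j$.

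Exact minimality is a system of linear inequalities on the $\lambda_k$, with bounded integer coefficients and integer constant terms. Such a system, if satisfied up to $o(1)$, has a rational solution at distance $o(1)$. To see this, argue by contradiction: reduce the $\lambda_k$ modulo integers and pass to a limit, which lies in a rational polyhedron of solutions. We replace the $\lambda_k$ by such a solution. Lemma 4.1 remains true.

For general $c$ and $\xi$, the product $\mathrm{Disc}(R)R(\xi)$ is now a monomial times a unit, and so is each factor. The same holds for $h$. Place $\xi$ at infinity. Since $e_j(R(\xi))$ is the least $e_j$-value of a coefficient of $R$, the polynomial $R/R(\xi)$ is monic with holomorphic coefficients on a cover. Its discriminant is a monomial times a unit. By the Abhyankar–Jung theorem (see [PR12]), its roots are convergent series in $y^{1/q'},y'$ for some $q'$. This also applies to $h$.

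For each $T$ choose two such general forms $R_T,R_T'$, and let $A_T$ index the roots of $R_T$. Since $\mathcal V$ is finite, we can require that these forms realize, for the lattices of Lemma 4.1, the minima defining the functions of 3.5. For (d), it is enough to require this for each homogeneous component in $W$.

Let $a$ be a root of one of these forms or of $h$, and write $F(a+Z)=\sum F_kZ^k$. Then
$$F(v;a,\theta r(v))=\min_k\big(v(F_k)+k\theta r(v)\big)\ \ge\ \sum_jv_j\,F(e_j;a,\theta r_j).\tag{4.2.1}$$
By (3.5.1) and (4.0.1), the sum of the left sides over the roots of $G$ is almost additive. So each of them is almost additive. Taking $F=P$ and dividing by $M$ gives (3).

When $F$ is a test form, we apply (4.2.1) to each of its linear factors. We find that $\min(v(a_\alpha-a_\beta),\theta r(v))$ is almost additive for every $\theta\in[0,1]$. Put $g_j=\min(e_j(a_\alpha-a_\beta),r_j)$ and $\theta_{\alpha\beta}=\sum g_j/\sum r_j$, with any value if $\sum r_j=0$. Comparing $\theta=1$ with $\theta=\theta_{\alpha\beta}$ at $v=\mathrm{ord}_b$ gives
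$$\sum_j\min(g_j,\theta_{\alpha\beta}r_j)=\sum_jg_j+o(1).$$
Hence $g_j=\theta_{\alpha\beta}r_j+o(1)$, and (2) follows. This argument also covers the roots of $R'_T$.

For $\alpha\in A_T$, let $\theta_\alpha$ be the largest $\theta_{\alpha\beta}$ with $a_\beta$ a root of $R'_T$. For these roots,
$$v(a_\alpha-a_\beta)\le v(\mathrm{Res}(R_T,R'_T))+o(1)\le r(v)+o(1).$$
So (1) follows from (2) and Lemma 3.2.

Finally, the Galois group of the cover permutes the balls of given depth $s$ in $\Gamma_T(e_j)$, and there are at most $d$ of them. An element fixes $E(a_\alpha,s)$ exactly when it fixes all monomials of $a_\alpha$ with $\chi_j<s$. This proves (4) for $A_T$. For $A_h$, use the degree bound on the irreducible factors of $h$. ∎

## §5. The Farey model and the induction step

**5.1. Steps and walls.** A *Farey number* is a nonnegative rational number with denominator $\le Q$. Put $\delta=1/10Q^2$. If $k<k'$ are consecutive Farey numbers, their mediant $m$ is at distance $\ge5\delta$ from both. Moreover
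$$\mathrm{den}(k)\,(m-k)=\mathrm{den}(k')\,(k'-m)<1/Q.\tag{5.1.1}$$

A *step* is a pair $(j,m)$, where $\Delta_j$ is a component of $\Delta$ and $m\le r_j$ is such a mediant. Its *time* is $m/r_j$. Number the steps $\sigma=1,2,\dots$ so that their times $\tau_\sigma$ are nondecreasing, and put $\tau_0=0$.

Let $E$ be a ball of depth $m+\delta$ in some $\Gamma_T(e_j)$. It has at most $d$ conjugates, so it has a center $a$ of ramification index $\le d$ at $e_j$. Two such centers agree to order $k'$, since their first differing Puiseux exponent is a Farey number. We call $E(a,k')$ a *vertex* of the step $(j,m)$. We also count as vertices the balls of depth $k'$ around the roots of $h$.

The vertices depend on no local choice. They are finite in number, by Lemma 3.2 and the proof of Lemma 3.6.

At $b\in B'$, apply Proposition 4.2 to a finite set of members producing all the vertices. Let $a_\alpha^\flat$ be the sum of the terms of $a_\alpha$ whose exponents have Farey coordinates. By 4.2 (4), $a_\alpha^\flat=a_\alpha$ for $\alpha\in A_h$, and in general
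$$v(a_\alpha-a_\alpha^\flat)\ge\theta_\alpha r(v)-o(1).\tag{5.1.2}$$
Call $(j,m)$ *active* for $\alpha$ if the ball $E(a_\alpha^\flat,k')$ over $e_j$ is one of its vertices. For fixed $j$, the active steps form an initial segment. For $\eta$ small, 4.2 (1) gives:

- (A) every vertex of $(j,m)$ is $E(a^\flat_\alpha,k')$ for some $\alpha$ with $m\le\theta_\alpha r_j$;
- (B) if $m+2\delta\le\theta_\alpha r_j$, then $(j,m)$ is active for $\alpha$.

Let $\kappa_j(\sigma)$ be the depth $k'$ reached by the last step $(j,m)$ with number $\le\sigma$, or 0 if there is none. Define $\kappa_j(\alpha,\sigma)$ in the same way, using only the steps active for $\alpha$. When $\tau_\sigma\le\theta_\alpha$, the *wall* $W(\alpha,\sigma)$ is the pair
$$\big(\kappa,\ a_\alpha^\flat\bmod y^\kappa\big),\qquad\kappa=\kappa(\alpha,\sigma).$$
Let $m_j^-<m_j^+$ be the mediants adjacent to $\kappa_j$, with $m_j^-=0$ if $\kappa_j=0$. By (B), we have $m_j^-\le\tau_\sigma r_j\le m_j^++2\delta$. Hence, by (5.1.1),
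$$\mathrm{den}(\kappa_j)\,|\kappa_j-\tau_\sigma r_j|\le2/Q.\tag{5.1.3}$$

**5.2. Lemma.** *If $\tau_\sigma\le\min(\theta_\alpha,\theta_\beta)$, one of the following holds.*

1. *$y^{\kappa(\sigma)}$ divides $a_\alpha^\flat-a_\beta^\flat$, and $W(\alpha,\sigma)=W(\beta,\sigma)$.*
2. *$a_\alpha^\flat-a_\beta^\flat$ is $y^\chi$ times a unit, where $\chi=\kappa(\alpha,\sigma')=\kappa(\beta,\sigma')$ for some $\sigma'<\sigma$.*

*Proof.* If the divisibility holds, the same steps up to $\sigma$ are active for $\alpha$ and for $\beta$, and we get (1).

Otherwise, for some $j$, the difference has a term whose $j$-th exponent is a Farey number $<\kappa_j(\sigma)$. This exponent is $\le\tau_\sigma r_j-5\delta$. Write $\theta=\theta_{\alpha\beta}$. By 4.2 (2), we get $\theta r_j\le\tau_\sigma r_j-4\delta$, and then
$$\mathrm{ord}_b(a_\alpha-a_\beta)=\theta\sum r_i+o(1),\qquad e_i(a_\alpha-a_\beta)\ge\theta r_i-o(1)\quad\text{for all }i.$$
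So a term of least order of $a_\alpha-a_\beta$ does not involve $y'$, and its exponent $\chi$ satisfies $\chi_i=\theta r_i+o(1)$. By 4.2 (4), applied to the index $j$, the $\chi_i$ are Farey numbers. Every exponent of $a_\alpha^\flat-a_\beta^\flat$ has Farey coordinates $\ge\chi_i-o(1)$, hence $\ge\chi_i$. Thus this difference is $y^\chi$ times a unit.

The steps $(i,m)$ of time $\le\theta$ are exactly those with $m<\chi_i$. By (B) they are active for both indices. We take for $\sigma'$ the last step of time $\le\theta$, or 0 if there is none. ∎

We now modify $B'\times\mathbb P^1$, working over the local covers with coordinates $(y^{1/q},y')$, where $q=Q!$. At step $\sigma=(j,m)$, the vertices define a subscheme over the generic point of $\Delta_j$. It is given by $x\equiv a \bmod y_j^{k'}$ on the components of depth $k$. We blow up its schematic closure. Let $X_\sigma$ be the model obtained after $\sigma$ steps.

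**5.3. Lemma.** *The fibre of $X_\sigma$ over $b$ is a tree of lines, indexed by the walls $W(\alpha,\sigma')$ with $\sigma'\le\sigma$. The line of a wall $(\kappa,a)$ has coordinate $(x-a)/y^\kappa$, and the nodes have equations $uu'=y_j^{k'-k}$. If $\tau_\sigma\le\theta_\alpha$, the section $x=a_\alpha^\flat$ passes through a smooth point of the fibre, on the line $W(\alpha,\sigma)$.*

*Proof.* We use induction on $\sigma$. By (A), each vertex of the step $\sigma=(j,m)$ is given by a section $a_\alpha^\flat$ with $\tau_\sigma\le\theta_\alpha$. This section passes through a smooth point of the line $W(\alpha,\sigma-1)$. So the closure of the vertex is
$$\{u=y_j^{k'-k}=0\},\qquad u=(x-a_\alpha^\flat)/y^{\kappa(\alpha,\sigma-1)}.$$
Let $\beta$ be any index with $\tau_\sigma\le\theta_\beta$. In case 5.2 (1), $\beta$ defines the same subscheme. In case 5.2 (2), its section passes through a different point of the fibre. The center is therefore a disjoint union of such subschemes, and each section under consideration either contains one of them or misses them all. Blowing up attaches the new lines as stated. ∎

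On the last model, the roots of $h$ are sections through smooth points. They are disjoint. Indeed, the difference of two roots is $y^\chi$ times a unit, with $\chi_j$ a Farey number $\le r_j$, since $\mathrm{Disc}(h)\in\mathcal R$. All steps are active for these roots, so their last walls have $\kappa\ge\chi$.

The centers are canonical. Hence the quotients of the last models by the Galois groups glue to a normal projective variety $Y$, birational over $B'\times\mathbb P^1$. Let $D$ be the union of the preimage of $\Delta$ and the strict transform of $\{h=0\}$. We group its vertical components according to the index $j$ and the depth.

**5.4. Proposition.** *Let $\eta$ be small enough. For every $T\in\mathcal F$ and $p\in Y$, there is a $Q^{2n}$-chart of $(Y,D)$ at $p$ in which $T$ has residual Lelong number $\le4n/t$.*

*Proof.* Lift $p$ to a point $\tilde p$ of the last model over $b$. Include $T$ among the members in Proposition 4.2, and choose $x$ finite at $\tilde p$. If $\tilde p$ is a smooth point of the fibre, let $W(\beta,\sigma)$ be its line. If it is a node, let $W(\beta,\sigma)$ be the deeper of its two lines, with $\sigma$ the step that created it. Put $\kappa=\kappa(\beta,\sigma)$ and $\tau=\tau_\sigma$.

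*The chart.* We choose a center $a\equiv a_\beta^\flat\bmod y^\kappa$. If a root of $h$ passes through $\tilde p$, take this root. Otherwise keep only the terms of $a^\flat_\beta$ that are not divisible by $y^\kappa$. At a smooth point, add a constant multiple of $y^\kappa$, so that $u=(x-a)/y^\kappa$ vanishes at $\tilde p$. In all cases, the stabilizer of $\tilde p$ is the subgroup fixing $a$.

A term not divisible by $y^\kappa$ has some exponent $\chi_j\le\theta_\beta r_j-5\delta$. By 4.2 (4), the exponents of $a$, except perhaps $\kappa$, lie in a lattice of index $e\le d^{n-1}$ over $\mathbb Z^l$. So $Y$ is toric at $p$ in the variables $y$ and $x-a$, up to the smooth factor $y'$. Its lattice of weights is contained in $\mathbb Z^l\times\mathbb Z$, and contains the vectors
$$e\,\mathrm{den}(\kappa_j)\,(e_j,\kappa_j),\qquad j\le l.$$
The cone is spanned by these vectors and one more. At a smooth point the last vector is $(0,1)$. At the node of a step $(i,m)$ from $k$ to $k'$, it is $e\,\mathrm{den}(k)\,(e_i,k)$. These generators define a chart as in 2.3, whose group has order $\le(eQ)^n\le Q^{2n}$.

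*The estimate.* Denote the generators other than $(0,1)$ by $(v^i,s_i)$. By (5.1.3), and by (5.1.1) for the extra generator at a node,
$$|s_i-\tau r(v^i)|\le2e/Q\le2/d.\tag{5.4.1}$$
The order at the origin of the chart restricts on the base to a valuation $v\in\mathcal V$, with $v_j=\sum_iv^i(y_j)$. Put $s_0=\sum s_i$. The multiplicity of $T$ at the origin is $T(v;a,s_0)$ at a node, and $T(v;a,s_0+1)$ at a smooth point. Its coefficients along the vertical boundary divisors are the $T(v^i;a,s_i)$.

At the depths $s_0$ and $s_i$ we may replace $a$ by $a_\beta^\flat$. The slopes of $T$ are at most $c$. So (5.4.1), (5.1.2) and 4.2 (3) give
$$\begin{aligned}
T(v;a,s_0)&\le T(v;a_\beta,\tau r(v))+2nc/d+o(1)\\
&\le\sum_iT(v^i;a_\beta,\tau r(v^i))+2nc/d+o(1)\\
&\le\sum_iT(v^i;a,s_i)+4nc/d+o(1).
\end{aligned}$$
This settles the case of a node.

At a smooth point, we claim that $E(a,s_0+3n/d)\notin\Gamma_T(v)$. Otherwise 4.2 (1) and (5.1.2) give $\alpha\in A_T$ with
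$$v(a_\alpha^\flat-a)>s_0,\qquad\theta_\alpha r(v)>s_0+2n/d.$$
By (5.4.1), $\theta_\alpha>\tau$, so Lemma 5.2 applies to $\alpha,\beta,\sigma$. In its second case we have $\chi\le\kappa$ and $v(y^\chi)\ge s_0=v(y^\kappa)$, hence $\chi=\kappa$. In both cases $y^\kappa$ divides $a_\alpha^\flat-a$, and the quotient vanishes at $b$. Thus the section $a_\alpha^\flat$ passes through $\tilde p$.

On the other hand, (5.1.1) gives $\sum v_j(m_j^++2\delta)\le s_0+2n/d$. So $\theta_\alpha r_j>m_j^++2\delta$ for some $j$, and the step $(j,m_j^+)$ is active for $\alpha$ by (B). By Lemma 5.3, after this step the section lies on a line whose $j$-th exponent exceeds $\kappa_j$. Later blow-ups can only increase this exponent. This contradiction proves the claim.

By Lemma 3.3, $T$ has mass $<2/t$ in $E(a,s_0+3n/d)$. Therefore
$$T(v;a,s_0+1)\le T(v;a,s_0)+3nc/d+2/t.$$
Since $d=4ct$, the residual Lelong number is at most $(7n/4+2)/t+o(1)\le4n/t$. ∎

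**5.5.** *Proof of Theorem 1.3.* Apply Proposition 2.4 to $(Y,D)$, with $\mu=Q^{2n}=d^{2n^2}$ and $\lambda=1/4n^2$. We obtain a smooth projective pair $(X',D')$ such that $D'$ contains the preimage of $\{h=0\}$, and
$$\nu_{D'}(T,p')\le C(n)\,(4ct)^{1/2}\,\frac{4n}t\qquad\text{for all }T\in\mathcal F,\ p'\in X'.$$
We choose $t$ first, so that the right side is $\le\varepsilon$. This determines $h$ and $\mathcal G$, and $\eta$ is chosen last. The induction is complete. ∎

## §6. Attenuation on projective manifolds

**6.1.** *Proof of Theorem 0.2.* Choose a finite morphism $f:X\to\mathbb P^n$, of degree $k$. Regard $\mathbb C^n$ as an open subset of both $\mathbb P^n$ and $(\mathbb P^1)^n$. We consider three quasi-psh functions on $(\mathbb P^1)^n$:

- the one defined by a potential of $f_*T$ on $\mathbb C^n$ with logarithmic growth;
- the one defined by a reduced divisor containing $(\mathbb P^1)^n\smallsetminus\mathbb C^n$ and the branch locus of $f$ in $\mathbb C^n$;
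- the one defined by the base ideal of the rational map $(\mathbb P^1)^n\dashrightarrow\mathbb P^n$.

Theorem 1.3 gives a common $\varepsilon'$-attenuation $(Z,D_Z)$, with $\varepsilon'<1$. The residual Lelong numbers of the last two functions are integers, so they vanish. Hence $Z\to\mathbb P^n$ is a morphism, and $f$ is étale over the image of $Z\smallsetminus D_Z$. On $Z\smallsetminus D_Z$, the pull-back of $f_*T$ is the current given by the first function. So its residual Lelong numbers are $\le\varepsilon'$.

Let $Y$ be the normalization of $Z$ in $\mathbb C(X)$, and $D$ the preimage of $D_Z$. Then $Y\to X$ is a birational morphism. The finite map $Y\to Z$ is branched only along $D_Z$. So $(Y,D)$ has $k^n$-charts of the form $y_j=z_j^{k_j}$, with $k_j\le k$.

Outside $D$ we have $T\le f^*f_*T$. The residual Lelong numbers of $T$ in these charts are therefore $\le k\varepsilon'$. Proposition 2.4 now gives a $C(n,k)\varepsilon'$-attenuation of $T$, and $\varepsilon'$ is arbitrary. ∎

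**6.2. Corollary.** *Let $\varphi$ be psh near $0\in\mathbb C^n$ and locally bounded outside $0$. For every $\varepsilon>0$, there is a smooth projective modification of a neighborhood of $0$ on which $dd^c\varphi$ is the sum of a simple normal crossing $\mathbb R$-divisor and of a closed positive current with Lelong numbers $\le\varepsilon$.*

*Proof.* For $r$ small and $A$ large, $A\log(|z|/r)$ is smaller than $\varphi$ near $|z|=r/2$ and larger than $\varphi$ near $|z|=2r$. Taking the maximum on the intermediate shell extends the germ to a psh function of logarithmic growth on $\mathbb C^n$. Apply Theorem 0.2 to the resulting current on $\mathbb P^n$. ∎

**6.3. Remark.** The proof depends on a global fibration by curves, and the modifications it produces are not canonical. For this reason they cannot be patched on an arbitrary compact Kähler manifold.
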